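\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\eps{\varepsilon}
\def\pp{\partial}
\def\gl{\lambda}
\def\gf{\varphi}
\def\Div{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\Id{\operatorname{Id}}
\def\Vol{\operatorname{Vol}}

\begin{document}

\title[Ends and stability of extremal domains]{Ends and stability of extremal domains for the first eigenvalue of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that if a domain $\Omega\subset\RR^2$ of finite topology carries a positive solution of
$$
\Delta u+\gl u=0 \ \mbox{ in }\Omega,\qquad u=0,\quad |\nabla u|=1\ \mbox{ on }\pp\Omega,
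$$
then each of its ends converges exponentially to a periodic band. This is the planar case of a conjecture of Ros and Sicbaldi, and the counterpart of the Korevaar--Kusner--Solomon theorem on the ends of constant mean curvature surfaces. The proof covers a class of equations $\Delta u+f(u)=0$ that also contains Serrin's torsion problem. We then show that the extremal domains bifurcating from the cylinder $B^n\times\RR$ are, near the cylinder, local minimizers of the first eigenvalue in $\RR^n\times S^1$ if and only if $n\ge4$. This answers a question of Schlenk and Sicbaldi.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The problem}
Let $\Omega\subset\RR^{n+1}$ be a smooth connected domain with non-empty boundary. We study the overdetermined system
\begin{equation}\label{e:sys}
\left\{\begin{array}{ll}
\Delta u+f(u)=0,\quad u>0 &\mbox{in }\;\Omega\\
u=0,\quad |\nabla u|=1 &\mbox{on }\;\pp\Omega .
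\end{array}\right.
\end{equation}
A domain for which \eqref{e:sys} is solvable with $f(u)=\gl u$ is called {\it extremal}. When it is bounded, it is a critical point of the first Dirichlet eigenvalue $\gl_1$ at fixed volume, and it is a ball by Serrin's theorem \cite{Se}.

Berestycki, Caffarelli and Nirenberg \cite{BCN} expected a similar rigidity for unbounded domains. Sicbaldi \cite{Si} disproved this by perturbing the cylinder $B^n\times\RR$. Schlenk and Sicbaldi \cite{SS} then obtained, for each $n\ge1$, a smooth family of extremal domains
\begin{equation}\label{e:SS}
\Omega_s=\Bigl\{(x,t)\in\RR^n\times\RR \ \Bigm|\ \|x\|<1+s\cos\tfrac{2\pi t}{T_s}+O(s^2)\Bigr\}
\end{equation}
of period $T_s$. They asked three questions. Is the quotient $\widetilde\Omega_s\subset\RR^n\times\RR/T_s\ZZ$ a local minimizer of $\gl_1$? Does this family exhaust the unbounded extremal domains contained in a cylinder? What is the sign of $\pp_sT_s$ at $s=0$?

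The domains $\Omega_s$ resemble Delaunay surfaces. Those surfaces owe their place in the theory of constant mean curvature to two theorems. Meeks \cite{Me} proved that each annular end of a properly embedded surface lies in a cylinder, and Korevaar, Kusner and Solomon \cite{KKS} proved that it converges exponentially to a Delaunay surface. Ros and Sicbaldi \cite{RS} established the analogue of the first theorem for planar extremal domains, and conjectured the analogue of the second.

For constant $f$, periodic solutions were found in \cite{FMW}, and the whole planar family was described by Cerezo, Fern\'andez and Mira \cite{CFM}. Hauswirth and Mira \cite{HM} have recently shown, by means of the mKdV hierarchy, that this family contains all planar solutions with two ends. They note that their proof does not apply to $f(u)=\gl u$, and they propose the description of all solutions of finite topology as a further goal.

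\subsection{Main results}
In the plane we assume that
\begin{equation}\label{e:H}
f \mbox{ is real analytic near }[0,\infty),\quad \frac{f(s)}s \mbox{ is non-increasing on }(0,\infty),\quad \inf_{s\ge1}f(s)>0 .
\end{equation}
Examples are $\gl s$, positive constants, their sums, and $\log(1+s)$. Since any non-zero Neumann constant can be scaled to $1$ without affecting \eqref{e:H}, the normalization in \eqref{e:sys} is no restriction. We put $W(s)=\frac12-\int_0^sf$.

A planar domain has {\it finite topology} if $\pp\Omega$ has finitely many components. If it carries a solution, then by Lemma~\ref{l:grad} below it contains no large disc. Hence $\overline\Omega$ is the union of a compact set and finitely many {\it ends}. An end is a closed set $E\cong[0,1]\times[0,\infty)$, bounded by two unbounded arcs of $\pp\Omega$ and one compact arc crossing $\Omega$.

A {\it band} is a solution $u$ of \eqref{e:sys} on a domain $\{|x|<h(t)\}\subset\RR^2$, where $h\colon\RR\to(0,\infty)$ is bounded, the boundary has bounded curvature, $u$ is even in $x$, and $u_x\le0$ for $x>0$. Its {\it force}
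\begin{equation}\label{e:F}
F=\int_0^{h(t)}\Bigl(\tfrac12u_x^2-\tfrac12u_t^2+W(u)\Bigr)\,dx
\end{equation}
does not depend on $t$. A {\it Delaunay band} is a band that is periodic in $t$. This includes the {\it straight strip}, the unique band independent of $t$. We write $\gf(x)$ for the solution on the straight strip and $F_*$ for its force. The solution on a Delaunay band extends analytically across the boundary, and we use this extension freely.

\begin{theorem}\label{t:main}
Let $f$ satisfy \eqref{e:H}, let $u$ solve \eqref{e:sys} on a domain $\Omega\subset\RR^2$ of finite topology, and let $E$ be an end of $\Omega$. Then there are a Delaunay band $U$ on $\{|x|<h(t)\}$, a number $\alpha>0$ and Euclidean coordinates $(x,t)$ such that, outside a compact set,
$$
E=\{(x,t)\mid t\ge t_0,\ -h_-(t)\le x\le h_+(t)\}
$$
and, for every $l\ge0$,
$$
|\pp_t^l(h_\pm-h)|+|\nabla^l(u-U)|\le C_l\,e^{-\alpha t}.
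$$
The force $F$ of $U$ lies in $(0,F_*]$ and determines $U$ up to translation in $t$.
\end{theorem}

No bound on $u$, on the curvature of $\pp\Omega$ or on the width of the necks is assumed.

\begin{corollary}\label{c:main}
Under the same assumptions, $\pp\Omega$ has bounded curvature. If the ends have directions $e_i$ and forces $F_i$, then $\sum_iF_ie_i=0$. If $\Omega$ has exactly two ends, then it is a Delaunay band.
\end{corollary}

Our second result holds in every dimension. It settles the first and third questions of \cite{SS} for the domains \eqref{e:SS} near the cylinder.

\begin{theorem}\label{t:stab}
Let $n\ge1$. Then $T_{-s}=T_s$, so that $\pp_sT_s=0$ at $s=0$. Moreover, for small $s\neq0$ the following holds.
\begin{itemize}
\item[i)] If $n\le3$, then $\widetilde\Omega_s$ is not a local minimizer of $\gl_1$ among domains of the same volume. The scale-invariant function $s\mapsto\gl_1(\widetilde\Omega_s)T_s^2$ has a non-degenerate maximum at $0$.
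\item[ii)] If $n\ge4$, then $\widetilde\Omega_s$ is a strict local minimizer, up to translations, among $C^2$-close domains of the same volume. The same function has a non-degenerate minimum at $0$.
\end{itemize}
\end{theorem}

\begin{remark}
Unduloids show a similar dependence on the dimension. By Pedrosa and Ritor\'e \cite{PR}, they never solve the isoperimetric problem in $\RR^n\times S^1$ if $n\le7$, while some of them do if $n\ge9$.
\end{remark}

\begin{remark}
The main point in Theorem~\ref{t:main} is that there is no ordinary differential equation for the profile of a band. We replace it by a topological fact: every nodal domain of the difference of two bands, or of an even Jacobi field, runs from the axis to the boundary.

Several other ingredients are borrowed. The overall plan is that of \cite{KKS}, and the decay argument is of the kind used in \cite{KMPS}. The blow-up at points of large curvature goes back to \cite{RRS}, and the idea of excluding it by a flux is taken from \cite{HM}. For constant $f$, Proposition~\ref{p:class} is essentially the theorem of \cite{HM}. Planar nodal arguments in uniqueness proofs are familiar from \cite{FL}. Periodicity is deduced from uniqueness of Cauchy data at one point also in \cite{Bo}, for the boundary Yamabe equation, where that uniqueness comes from spectral estimates; see also \cite{JLX}.
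\end{remark}

The last statement of Corollary~\ref{c:main} concerns the second question of \cite{SS} for $n=1$. We do not settle that question for $n\ge2$: the sliding argument in Lemma~\ref{l:diff} has no analogue for rotational domains.

\medskip\noindent
{\bf Open problem 1.} {\it Is every unbounded extremal domain contained in a cylinder of $\RR^{n+1}$, $n\ge2$, periodic?}

\medskip\noindent
{\bf Open problem 2.} {\it Is the space of simply connected planar extremal domains with $k\ge3$ ends, modulo isometries, a manifold of dimension $2k-3$?}

\medskip
In Section~\ref{s:flux} we bound the curvature of an end. Sections~\ref{s:nodal} and~\ref{s:class} classify bands and their Jacobi fields. Theorem~\ref{t:main} and its corollary are proved in Sections~\ref{s:limits} and~\ref{s:exp}. Sections~\ref{s:bend} and~\ref{s:stab}, which do not depend on the earlier ones, contain the proof of Theorem~\ref{t:stab}.

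\section{Fluxes and a curvature estimate}\label{s:flux}

Until the end of Section~\ref{s:exp} we work in the plane and assume \eqref{e:H}. Then $f>0$ on $(0,\infty)$ and $f'(s)\le f(s)/s$. We denote the outward unit normal by $\nu$, and the curvature of the boundary by $\kappa$, with $\kappa>0$ for a disc.

Limits of solutions may have two boundary arcs that touch from outside. We therefore call {\it generalized solution} a solution of \eqref{e:sys} on a complete connected flat surface $\Sigma$ with non-empty smooth boundary, which is isometrically immersed in $\RR^2$ with embedded interior. We identify the interior with its image. By \cite{KN}, $\pp\Sigma$ is analytic and $u$ is analytic up to the boundary.

\subsection{Compactness}

\begin{lemma}\label{l:grad}
For every generalized solution, the functions $u$, $|\nabla u|$ and $\dist(\cdot,\pp\Sigma)$ are bounded by a constant depending only on $f$.
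\end{lemma}

\begin{proof}
Let $d=\dist(p,\pp\Sigma)$, and let $A$ be the mean of $u$ on the disc $D=B(p,d/2)$. Since $u$ is positive and superharmonic on $B(p,d)$, we have $u\ge cA$ on $D$. Compare $u$ with a multiple of $\log(d/|\cdot-p|)$ on $B(p,d)\setminus D$. At a boundary point nearest to $p$ this gives $1\ge cA/d$.

By \eqref{e:H}, $f(s)\ge c_0\min(s,1)$ for some $c_0>0$. Let $\phi$ be the first eigenfunction of $D$ with maximum $1$, and let $c_1/d^2$ be its eigenvalue. If $c_1/d^2<c_0$, then $s\phi$ is a subsolution for $0<s\le c_0d^2/c_1$. Increasing $s$ from $0$, we get $u\ge c_0d^2\phi/c_1$, and so $cd^2\le A\le Cd$. Hence $d\le C$ in all cases. Since $|\Delta u|\le C(1+u)$, interior estimates now give $u(p)\le Cd$ and $|\nabla u(p)|\le C$.
\end{proof}

\begin{lemma}\label{l:comp}
Let $(\Sigma_i,u_i)$ be generalized solutions for nonlinearities $f_i\ge0$ that converge smoothly on compact sets, with $|\nabla u_i|\le C$. Let $p_i\in\Sigma_i$ be at bounded distance from $\pp\Sigma_i$, and assume that $|\kappa|\le C$ within intrinsic distance $R_i\to\infty$ of $p_i$. Then the boundary points in this region are touched by interior discs of a fixed radius. After translating $p_i$ to the origin, a subsequence converges smoothly, up to the boundary and on intrinsic balls, to a generalized solution.
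\end{lemma}

\begin{proof}
If the first claim fails, there are interior discs of radius $\delta_i\to0$ touching $\pp\Sigma_i$ at two points. Dilate by $1/\delta_i$. The boundary arcs through the two points converge to lines tangent to the unit disc. Since the arcs do not cross, these lines are parallel and distinct. The dilated functions converge in $C^1$, up to the boundary, to a bounded harmonic function on a strip that vanishes on the boundary and has unit gradient there. This is impossible.

We thus have boundary charts of fixed size and uniform $C^{1,\alpha}$ bounds for $u_i$. The partial hodograph transform \cite{KN} gives bounds on all derivatives of $u_i$ and of $\pp\Sigma_i$. The second claim follows.
\end{proof}

\subsection{The fluxes of an end}
The stress tensor
$$
S=\Bigl(\tfrac12|\nabla u|^2+W(u)\Bigr)\Id-\nabla u\otimes\nabla u
$$
satisfies $\Div S=0$ in $\Omega$ and $S\nu=0$ on $\pp\Omega$. For a Killing field $X$ and an arc $\gamma$ with unit normal $N$, we call $\int_\gamma\langle SX,N\rangle$ the {\it flux} of $X$ through $\gamma$. The fluxes of the two translations form the {\it force vector}, and the flux of a rotation is a {\it torque}.

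An end $E$ is simply connected. The divergence theorem therefore gives the following.
\begin{equation}\label{e:flux}
\parbox{0.85\textwidth}{The fluxes through a closed curve in $E$ vanish. The fluxes through an arc in $E$ with endpoints on $\pp\Omega$ either all vanish, or are, up to a common sign, those through the compact arc bounding $E$.}
\end{equation}
We call the latter the fluxes of $E$. A band has force vector $(0,2F)$ through each horizontal slice, and zero torque about the points of its axis.

\begin{proposition}\label{p:curv}
The curvature of $\pp\Omega$ is bounded on each end $E$.
\end{proposition}

\begin{proof}
Suppose not. By the usual selection of points, there are $y_i\in E\cap\pp\Omega$ tending to infinity such that $\eps_i=1/|\kappa(y_i)|\to0$ and $|\kappa|\le2/\eps_i$ within distance $R_i\eps_i$ of $y_i$, where $R_i\to\infty$. By Lemmas~\ref{l:grad} and~\ref{l:comp}, the functions $\eps_i^{-1}u(y_i+\eps_i\,\cdot)$ subconverge to a harmonic generalized solution $(\Sigma,v)$ with bounded gradient and $|\kappa(0)|=1$.

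The function $(|\nabla v|^2-1)_+$, extended by zero, is bounded and subharmonic on $\RR^2$, so it vanishes. As $v$ is not linear, $|\nabla v|<1$ in the interior. Hopf's lemma gives $-2\kappa=\pp_\nu|\nabla v|^2>0$ on $\pp\Sigma$. Two arcs with $\kappa<0$ cannot touch from outside, so $\Sigma$ is the closure of a smooth planar domain.

The dilation multiplies force vectors by $1/\eps_i$. By \eqref{e:flux}, the force vector through a given arc of $\Sigma$ with endpoints on $\pp\Sigma$ is a limit of vectors that either vanish or tend to infinity. It is therefore zero, and so is the force vector through any closed curve. This means that the cofactor matrix of the stress tensor of $v$,
$$
\nabla v\otimes\nabla v+\tfrac12\bigl(1-|\nabla v|^2\bigr)\Id ,
$$
is the differential of a map $Y\colon\Sigma\to\RR^2$ vanishing on $\pp\Sigma$. Extend $Y$ by zero. It is Lipschitz, and $DY$ is symmetric and non-negative, so $Y$ is the gradient of a convex function. Hence $\{Y=0\}$ is convex. Since $DY>0$ in the interior of $\Sigma$, the set $\{Y=0\}$ is exactly the complement of that interior.

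By Traizet's theorem \cite{Tr}, a smooth planar domain with finitely many boundary components that carries a solution of \eqref{e:sys} with $f=0$ is, up to similarity, a half-plane, the exterior of a disc, or the domain $\{|x|<\frac\pi2+\cosh t\}$. The first is excluded by $|\kappa(0)|=1$, the second because $E\cap\pp\Omega$ contains no closed curve, and the third because its complement is not convex.
\end{proof}

\section{Nodal domains on a band}\label{s:nodal}

Differentiating $|\nabla u|^2=1$ along the boundary gives $\pp_\nu\nabla u=-u_{\nu\nu}\nabla u$. A {\it Jacobi field} of $u$ is a solution of
\begin{equation}\label{e:jac}
\Delta z+f'(u)z=0\ \mbox{ in the domain},\qquad \pp_\nu z+u_{\nu\nu}z=0\ \mbox{ on the boundary}.
\end{equation}
Examples are $u_x$, $u_t$ and $tu_x-xu_t$.

\begin{lemma}\label{l:band}
Let $(\Sigma,u)$ be a non-compact generalized solution with bounded curvature, contained in a strip $\{|x|\le M\}$. Assume that $u$ is even in $x$ and that $u_x\le0$ for $x>0$. Then $u$ is a band. There is $c>0$ such that $h\ge c$ and $-u_x\ge cx$ for $x\ge0$. Every sequence of translates in $t$ subconverges to a band. Finally,
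\begin{equation}\label{e:xi}
F=\int_0^{h(t)}u_x^2\,\xi_t\,dx>0,\qquad\mbox{where }\ \xi=t-\frac{xu_t}{u_x}.
\end{equation}
\end{lemma}

\begin{proof}
The interior of $\Sigma$ is $\{|x|<h(t),\ t\in I\}$ for an unbounded interval $I$. Away from a finite endpoint of $I$, the boundary does not meet the axis. Having bounded curvature, it is then almost parallel to the axis wherever it is close to it. The interior discs of Lemma~\ref{l:comp} now show that $h\ge c$ there.

Assume first that $I=\RR$. By the strong maximum principle, $u_x<0$ at interior points with $x>0$. By Hopf's lemma, $u_{xx}<0$ on the axis and, in view of \eqref{e:jac}, $u_x<0$ on $\{x=h(t)\}$. The same holds for all limits of translates. Hence $-u_x\ge cx$.

The function $P=\frac12|\nabla u|^2-W(u)$ vanishes on the boundary, and
\begin{equation}\label{e:P}
P_x=u_tu_{xt}-u_xu_{tt}.
\end{equation}
Thus $u_x^2\xi_t=u_x^2+xP_x$, and an integration by parts gives the equality in \eqref{e:xi}. As a quotient of two Jacobi fields, $\xi$ satisfies $\Div(u_x^2\nabla\xi)=0$ and $\pp_\nu\xi=0$. Since $\xi-t$ is bounded, we get
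$$
cR-C\le\int_{\{x>0,\ |t|<R\}}u_x^2|\nabla\xi|^2=2RF+O(1).
$$
So $F>0$.

If $I$ had a finite endpoint, each slice would cut off a compact set, and $F$ would vanish. A limit of translates towards the infinite end of $I$ would then have $I=\RR$ and $F=0$, a contradiction.
\end{proof}

We work in the half-plane $H=\{x\ge0\}$ and extend all functions by zero outside their closed bands. A {\it nodal domain} of $w$ is a component of $\{w>0\}\cap H$ or of $\{w<0\}\cap H$. We say that $w$ is {\it crossing} if every nodal domain $D$ has the following two properties.
\begin{itemize}
\item[(A)] $D$ meets the axis $\{x=0\}$.
\item[(B)] $D$ contains the left endpoint of a horizontal ray on which $w$ does not take the sign opposite to its sign on $D$.
\end{itemize}

We shall use the following form of Picone's inequality. Let $D\subset H$ be a nodal domain on which $w$ is positive, bounded and locally Lipschitz. Let $\rho>0$ on $D$, and assume that
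$$
\Delta w+qw=0,\qquad \Delta\rho+q\rho\le0\qquad\mbox{in }D
$$
with $q$ bounded. Assume also that $w$ and $\rho$ satisfy the same Neumann or Robin condition where $D$ meets the axis or the boundary. Then
\begin{equation}\label{e:pic}
\int_D\rho^2\,|\nabla(\eta w/\rho)|^2\le\int_Dw^2\,|\nabla\eta|^2
\end{equation}
for each cut-off function $\eta(t)$. Indeed, the quadratic form of the problem at $\phi=\eta(w-\delta)_+\mathbf 1_D$ is at least $\int\rho^2|\nabla(\phi/\rho)|^2$, and it tends to the right side of \eqref{e:pic} as $\delta\to0$. Since $D$ lies in a strip, the right side tends to $0$ for suitable $\eta\to1$. Hence {\it $w/\rho$ is constant on $D$.}

\begin{lemma}\label{l:diff}
The difference of two distinct bands $u,\tilde u$ is crossing.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider a component $D$ of $\{u>\tilde u\}\cap H$.

(B) If $\tilde u$ vanishes at a point of $D$, it vanishes on the ray to the right of that point, and we are done. Otherwise $w=u-\tilde u$ solves $\Delta w+qw=0$ in $D$, where by \eqref{e:H}
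$$
q=\frac{f(u)-f(\tilde u)}{u-\tilde u}\le\frac{f(\tilde u)}{\tilde u}.
$$
So \eqref{e:pic} applies with $\rho=\tilde u$, and $u=b\tilde u$ on $D$ with $b>1$. By analyticity this holds on the intersection of the two bands. This contradicts $|\nabla u|=|\nabla\tilde u|=1$ on the boundary.

(A) Suppose that $D$ misses the axis. Then
\begin{equation}\label{e:below}
u(x,t)<\tilde u(0,t)\quad\mbox{on }D,
\end{equation}
since otherwise the whole segment from $(x,t)$ to the axis would lie in $D$. Hence for $(x,t)\in D$ there is a unique $\delta(x,t)\in(0,x)$ with $u(x,t)=\tilde u(x-\delta,t)$. Let $s=\sup_D\delta>0$, and choose $p_i\in D$ with $\delta(p_i)\to s$. Translate $p_i$ to the height $t=0$ and pass to the limit. We obtain bands $v,\tilde v$ and a point $p=(x_0,0)$ such that $p$ and $(x_0-s,0)$ lie in the respective closed half-bands and $v(p)=\tilde v(x_0-s,0)$.

Either $v(p)>\tilde v(p)$, or $v(p)=0$ and $\tilde v$ vanishes near $p$. In both cases, for large $i$, the set $D$ contains the part of $\{u>0\}$ in a neighbourhood of $p_i$ of fixed size. Now \eqref{e:below} and $v_x(p)<0$ exclude $x_0=s$. Therefore $x_0>s$, and
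$$
v(x,t)\le\tilde v(x-s,t)\quad\mbox{near $p$, with equality at }p.
$$
If $p$ is an interior point, the two sides coincide near $p$ by the strong maximum principle. If $p$ is a boundary point, they coincide by Hopf's lemma, since both have unit gradient at $p$. Continuing analytically to the left, we find $v_x(s,0)=\tilde v_x(0,0)=0$. This contradicts Lemma~\ref{l:band}.
\end{proof}

\begin{lemma}\label{l:lin}
Let $z\not\equiv0$ be a Jacobi field of a band $u$ that is even in $x$ and has at most polynomial growth. Then $z$ is crossing.
\end{lemma}

\begin{proof}
It suffices to show that each nodal domain $D$ meets both the axis and the boundary.

Assume first that $z$ is bounded on $D$. If $D$ misses the boundary, then \eqref{e:pic} with $\rho=u$ shows that $z$ is a multiple of $u$. But $u$ violates the boundary condition in \eqref{e:jac}. If $D$ misses the axis, then \eqref{e:pic} with $\rho=-u_x$ shows that $z$ is a multiple of $u_x$, which is odd. In particular, the lemma holds for bounded $z$.

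Now let $z$ be unbounded on $D$, say as $t\to+\infty$, and suppose that $D$ misses the axis or the boundary. Then, for large $t$, there is no path from the axis to the boundary on which $z\ne0$. Indeed, such a path would meet $D$, and hence lie in $D$.

Let $M(t)=\max_x|z(x,t)|$, and let $t_i$ maximize $e^{-t/i}M(t)$ on $[0,\infty)$. Then $t_i\to\infty$. The functions $z(x,t+t_i)/M(t_i)$ are bounded by $e^{|t|/i}$ for $t\ge-t_i$, so they subconverge to a bounded non-zero even Jacobi field of a limit band. By the first part, this field is non-zero along some path from the axis to the boundary. The same is then true for $z$ near the height $t_i$, a contradiction.
\end{proof}

\begin{lemma}\label{l:top}
Let $w$ be a function as in Lemma~\ref{l:diff} or Lemma~\ref{l:lin}.
\begin{itemize}
\item[i)] The functions $w$ and $w_t$ have no common zero on the axis.
\item[ii)] If $w$ is even in $t$, then $w(\cdot,0)$ does not change sign.
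\end{itemize}
\end{lemma}

\begin{proof}
i) Suppose that the origin is a common zero. The leading term of $w$ there is harmonic and even in $x$, hence a multiple of $\operatorname{Re}(t+ix)^l$ with $l\ge2$. So $H$ contains three consecutive nodal sectors at the origin, with alternating signs.

By (A), a simple arc $\gamma$ leaves the origin through the middle sector and runs in its nodal domain until it first returns to the axis. Together with a segment of the axis, $\gamma$ bounds a compact region that contains one of the two neighbouring sectors near the origin. The nodal domain of that sector is confined to this region. The ray given by (B) must then cross $\gamma$, where $w$ has the opposite sign. This is a contradiction.

ii) Suppose that $w(x_1,0)$ and $w(x_2,0)$ have opposite signs, with $0\le x_1<x_2$. By (A), the point $(x_2,0)$ is joined to the axis within its nodal domain. By (B), the point $(x_1,0)$ is joined to infinity by a path on which $w$ never has the sign of $w(x_2,0)$. Applying $t\mapsto|t|$, we may take both paths in the quadrant $\{x,t\ge0\}$. There they must intersect, which is impossible.
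\end{proof}

\section{Bands and their Jacobi fields}\label{s:class}

We begin with the straight strip. Its solution is determined by $\gf'^2=2W(\gf)$, so $\gf(0)$ is the unique positive zero of $W$. Consider the Sturm--Liouville operator $-\pp_x^2-f'(\gf)$ with the boundary condition $\pp_\nu\psi=f(0)\psi$. The function $\gf'$ lies in its kernel and has one zero. Hence the second eigenvalue is $0$, and the first is a negative number $-k^2$. Let $\psi$ be the first eigenfunction. By separation of variables,
\begin{equation}\label{e:strip}
(b_1\cos kt+b_2\sin kt)\,\psi(x)
\end{equation}
are the only even Jacobi fields of the strip with polynomial growth.

\begin{proposition}\label{p:class}
Every band is a Delaunay band. If it is not the strip, then after a translation it is symmetric about two lines $t=0$ and $t=L$, and $u_t>0$ for $0<t<L$. Two bands with the same force are translates of each other, and the strip has the largest force.
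\end{proposition}

\begin{proof}
{\it Periodicity.} If $u_t(0,t_1)=0$, then Lemma~\ref{l:top}\,i), applied to $u(x,t)-u(x,2t_1-t)$, shows that $u$ is symmetric about $t=t_1$. Assume that $u$ is not the strip. The critical points of $u(0,\cdot)$ are then isolated. Let $J$ be a maximal open interval without critical points. The Jacobi field $u_t$ vanishes on the slices at the finite endpoints of $J$, and it is crossing. So it does not change sign for $t\in J$. By the strong maximum principle and Hopf's lemma, it has no zero on the closed slices over $J$.

Suppose that $J$ is unbounded. Then $u$ converges monotonically to the strip at an infinite end of $J$. Since $|u_t|$ is a positive Jacobi field over $J$, the form
$$
\int\bigl(|\nabla\phi|^2-f'(u)\phi^2\bigr)+\int_{\pp}u_{\nu\nu}\phi^2
$$
is non-negative on functions supported over $J$. It is then non-negative for the strip. This fails for $\phi=\psi(x)\eta(t)$ with $\int\eta'^2<k^2\int\eta^2$. So $J$ is bounded, and the first two claims follow.

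{\it The range on the axis.} We have $u_{tt}\ge0$ on $t=0$ and $u_{tt}\le0$ on $t=L$. By \eqref{e:P}, and since $P=0$ on the boundary, $P(0,0)\le0\le P(0,L)$. That is,
\begin{equation}\label{e:range}
u(0,0)\le\gf(0)\le u(0,L).
\end{equation}

{\it Comparison of forces.} Let $u,\tilde u$ be bands that are not translates of each other. By Lemma~\ref{l:top}\,i), the functions $u(0,\cdot)$ and $\tilde u(0,\cdot)$ have no critical value in common. We may thus assume that $\max u<\max\tilde u$. By \eqref{e:range}, $\tilde u$ is not the strip; normalize it as in the statement. Let $g\colon[0,a]\to\RR$ be the restriction of $u$ to the half-slice through a maximum point. Then $\tilde u(0,0)<g(0)<\tilde u(0,\tilde L)$. By Lemma~\ref{l:top}\,ii),
$$
\tilde u(x,0)\le g(x)\le\tilde u(x,\tilde L)\quad\mbox{on }[0,a].
$$
Hence $g(x)=\tilde u(x,\tau(x))$ for a continuous function $\tau\colon[0,a)\to[0,\tilde L]$. By analyticity, $\tau$ is smooth off a discrete set. Its graph runs from the axis to the boundary of the band of $\tilde u$.

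Let $\Phi(x,t)$ be the integral \eqref{e:F} for $\tilde u$, taken from $0$ to $x$. It vanishes on the axis and equals $\tilde F$ on the boundary. Moreover $\Phi_t=\tilde u_x\tilde u_t$, because $\Div S=0$. Since $g'=\tilde u_x+\tilde u_t\tau'$,
$$
\frac d{dx}\Phi(x,\tau(x))=W(g)+\tilde u_xg'-\tfrac12|\nabla\tilde u|^2 .
$$
On the other hand $F=\int_0^a(\frac12g'^2+W(g))\,dx$. Therefore
$$
F-\tilde F=\frac12\int_0^a\bigl((g'-\tilde u_x)^2+\tilde u_t^2\bigr)\,dx>0 .
$$
So the force is a strictly decreasing function of $\max u$. By \eqref{e:range}, the strip has the smallest maximum.
\end{proof}

The last identity in this proof is Weierstrass's excess formula, with the half-period of $\tilde u$ in the role of a field of extremals.

\begin{proposition}\label{p:jac}
Let $z$ be a Jacobi field of polynomial growth of a band $U$.
\begin{itemize}
\item[i)] If $z$ is odd in $x$, it is a linear combination of $U_x$ and $tU_x-xU_t$.
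\item[ii)] Assume that $U$ is not the strip and is normalized as in Proposition~\ref{p:class}. If $z$ is even in $x$ and $\int z\,U_{tt}\,dx=0$ on the slice $t=0$, then $z$ is a multiple of $U_t$.
\end{itemize}
\end{proposition}

\begin{proof}
i) The smooth function $y=z/U_x$ satisfies $\Div(U_x^2\nabla y)=0$ and $\pp_\nu y=0$. So $\int_0^hU_x^2y_t\,dx$ is constant. By \eqref{e:xi}, we can make this constant zero by subtracting a multiple of $\xi$. Let $\mathcal E(R)$ be the integral of $U_x^2|\nabla y|^2$ over $\{x>0,\ |t|<R\}$, and let $\bar y(t)$ be the mean of $y$ on a slice for the weight $U_x^2$. This weight is comparable to $x^2$, for which Poincar\'e's inequality holds. Hence
$$
\mathcal E(R)=\Bigl[\int_0^hU_x^2\,(y-\bar y)\,y_t\,dx\Bigr]_{t=-R}^{t=R}\le C\,\mathcal E'(R).
$$
Since $\mathcal E$ grows at most polynomially, it vanishes, and $y$ is constant.

ii) Split $z$ into its even and odd parts in $t$. By Lemma~\ref{l:top}, the even part does not change sign on $t=0$, and $U_{tt}(0,0)\ne0$. Since $U_{tt}\ge0$ on $t=0$, the hypothesis and analyticity force the even part to vanish on this slice. It then has zero Cauchy data, so it vanishes identically. Subtract from the odd part a multiple of $U_t$ so that its $t$-derivative vanishes at the origin. The remainder is zero by Lemma~\ref{l:top}\,i).
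\end{proof}

\section{The limits of an end}\label{s:limits}

Let $\Omega$ and $E$ be as in Theorem~\ref{t:main}. Ros and Sicbaldi \cite[(T1)]{RS} proved that if a planar solution domain of finite topology contains no discs of arbitrarily large radius, then each end stays at bounded distance from a line. By Lemma~\ref{l:grad} this applies to $\Omega$. We choose coordinates such that $E\subset\{|x|\le M\}$ and $t\to+\infty$ along $E$.

Let $\mathcal X$ be the set of all limits, in the sense of Lemma~\ref{l:comp}, of translates of $u$ in the $t$-direction, based at points of $E$ tending to infinity. By Proposition~\ref{p:curv}, such limits exist along a subsequence of any sequence of base points. The members of $\mathcal X$ are non-compact generalized solutions in $\{|x|\le M\}$ with a common curvature bound. By a diagonal argument, limits of translates of members of $\mathcal X$ belong to $\mathcal X$.

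\begin{proposition}\label{p:lim}
After a translation in $x$, all members of $\mathcal X$ are translates in $t$ of a single Delaunay band $U$, and $E$ has the same fluxes as $U$.
\end{proposition}

\begin{proof}
We apply the moving line method to all members of $\mathcal X$ at once, extending them by zero. Let $\mu_+\in[-M,M]$ be the least number such that
\begin{equation}\label{e:mov}
v(2\mu-x,t)\ge v(x,t)\quad\mbox{for all }v\in\mathcal X\mbox{ and all }x\ge\mu\ge\mu_+ .
\end{equation}
In particular $v_x\le0$ for $x>\mu_+$. By minimality, there are $\mu_i\nearrow\mu_+$, members $v_i\in\mathcal X$ and points $p_i=(x_i,0)$ with $x_i>\mu_i$ and
\begin{equation}\label{e:viol}
v_i(2\mu_i-x_i,0)<v_i(p_i).
\end{equation}
Let $(\Sigma,v)\in\mathcal X$ be a limit based at $p_i$, and let $p=\lim p_i\in\Sigma$. The function $w=v(2\mu_+-x,t)-v(x,t)$ is non-negative and solves a linear equation on the cap $\{v>0,\ x>\mu_+\}$. We claim that it vanishes on a component of this cap. Let $\ell$ be the line $x=\mu_+$.

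Let $p$ be an interior point. If $p\notin\ell$, then $w(p)=0$ by \eqref{e:viol}, and the strong maximum principle applies. If $p\in\ell$, then $v_x(p)\ge0$ by \eqref{e:viol}, and Hopf's lemma applies.

Let $p\in\pp\Sigma\setminus\ell$. By \eqref{e:mov} and \eqref{e:viol}, its mirror image is also a boundary point. Both terms of $w$ then vanish at $p$ and have unit gradient there, and Hopf's lemma applies.

Finally, let $p\in\pp\Sigma\cap\ell$. Then $v_x(p)\le0$. Strict inequality would make $v_i$ decreasing on the segment from $(2\mu_i-x_i,0)$ to $p_i$, contrary to \eqref{e:viol}. So $\pp\Sigma$ is orthogonal to $\ell$ at $p$, and $v_x=v_{xt}=0$ there. Thus $w$ vanishes to order at least three at $p$. A non-zero homogeneous harmonic polynomial of degree at least three changes sign in every right angle. Hence $w$ vanishes near $p$.

This proves the claim. The component of the cap, its mirror image and the part of $\ell$ between them form a component of $\{v>0\}$. So $v$ is symmetric about $\ell$. By Lemma~\ref{l:band}, it is a band with axis $\ell$ and force $F>0$.

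A slice of this band is a limit of arcs in $E$ with endpoints on $\pp\Omega$. By \eqref{e:flux}, the force vector of $E$ is $\pm(0,2F)$. The flux of $(-t,x)$ is therefore unchanged by translations in $t$, and for $E$ it equals $\pm2F\mu_+$, with the same sign. Thus $\mu_+$ is determined by the fluxes of $E$.

Moving the lines from the left instead, we obtain a number $\mu_-$ given by the same formula. So $\mu_-=\mu_+$, and we may assume that both are $0$. By \eqref{e:mov} and its counterpart, every $v\in\mathcal X$ is even in $x$ and non-increasing for $x>0$. It is a band by Lemma~\ref{l:band}, and it has force $F$ by \eqref{e:flux}. Proposition~\ref{p:class} completes the proof.
\end{proof}

It follows that each point $(x,t)\in E$ with $t$ large lies in a piece of $E$ that is smoothly close to a long piece of a translate of the band. Every such piece contains the point $(0,t)$. Hence the slices of $E$ are single intervals $[-h_-(t),h_+(t)]$ for large $t$.

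\section{Exponential convergence}\label{s:exp}

Extend $U$ analytically to a small closed neighbourhood of its band, and put $U_s(x,t)=U(x,t-s)$. If $U$ is not the strip, $s$ is taken modulo the least period. Near the boundary we can write $|\nabla U_s|^2-1=2\beta U_s$ with $\beta$ analytic, and $\beta=(U_s)_{\nu\nu}$ on the boundary. Where $E$ is close to the band of $U_s$, the difference $w=u-U_s$ therefore solves the linear problem
\begin{equation}\label{e:w}
\left\{\begin{array}{ll}
\Delta w+\bigl(\int_0^1f'(U_s+\theta w)\,d\theta\bigr)w=0&\mbox{in }\;E\\[1mm]
\frac12\langle\nabla u+\nabla U_s,\nabla w\rangle=\beta w&\mbox{on }\;E\cap\pp\Omega .
\end{array}\right.
\end{equation}
This is an oblique derivative problem with uniformly smooth coefficients, and it converges to \eqref{e:jac} as $w\to0$. In particular, local bounds on $w$ imply the same bounds on its derivatives.

For large $t$ let $E_t=E\cap\bigl(\RR\times[t-1,t+1]\bigr)$ and
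$$
d(t)=\min_s\,\max_{E_t}|u-U_s|,\qquad D(t)=\sup_{t'\ge t}d(t').
$$
The minimum is over those $s$ for which $U_s$ is defined on $E_t$. Let $s(t)$ be a minimizer. By Proposition~\ref{p:lim}, $D(t)\to0$.

If $U$ is not the strip, then by analyticity the restriction of $U_s$ to a small disc centred on the axis defines an embedding of the circle of parameters $s$. Hence
\begin{equation}\label{e:phase}
\dist\bigl(s(t),s(t')\bigr)\le C\bigl(d(t)+d(t')\bigr)\quad\mbox{for }|t-t'|\le1 .
\end{equation}
For the strip we set $s(t)=0$, so that \eqref{e:phase} holds as well.

\begin{lemma}\label{l:decay}
There is $R>0$ such that $D(t+R)\le\frac12D(t)$ for all large $t$.
\end{lemma}

\begin{proof}
Otherwise there are $t_i\to\infty$ such that $\eps_i=d(t_i)>0$ and $d\le2\eps_i$ on $[t_i-i,\infty)$. Let $w_i=u-U_{s(t_i)}$. By \eqref{e:phase},
$$
|w_i|\le C\eps_i\,(1+|t-t_i|)
$$
on any window of fixed length around $t_i$, once $i$ is large. By \eqref{e:w}, the functions $w_i(x,t+t_i)/\eps_i$ subconverge smoothly to a Jacobi field $z$ of a translate of $U$, which we again call $U$. It has at most linear growth, and $\max_{|t|\le1}|z|=1$.

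The fluxes of $u$ and of $U_{s(t_i)}$ through a slice are equal. So the first variations of all fluxes in the direction $z$ vanish, where the endpoints of the slice are moved by $-z/U_x$.

By symmetry, the part of $z$ that is even in $x$ does not contribute to the variations of the horizontal force and of the torque. By Proposition~\ref{p:jac}\,i), the odd part is generated by a rotation and a horizontal translation. Since $F\ne0$, a rotation changes the horizontal force, and a horizontal translation changes the torque. Hence $z$ is even in $x$.

{\it Case 1: $U$ is not the strip.} The variation of \eqref{e:F} is
$$
\int_0^h\bigl(U_xz_x-U_tz_t-f(U)z\bigr)\,dx-(zU_x)\big|_{x=h}=\int_0^h(zU_{tt}-z_tU_t)\,dx .
$$
On a slice where $U_t=0$ this is the integral in Proposition~\ref{p:jac}\,ii). Hence $z=bU_t$. Replacing $s(t_i)$ by $s(t_i)-b\eps_i$, we obtain $d(t_i)=o(\eps_i)$, a contradiction.

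{\it Case 2: $U=\gf$.} Now $z$ has the form \eqref{e:strip}, and we need the force to second order. Let $I$ be a slice of $E$ and $w=u-\gf$. We have $\frac12\gf'^2+W(\gf)=\gf'^2$ and $\gf''=-f(\gf)$, while $w=-\gf$ on $\pp I$. Thus the terms of order zero and one in $w$ in the vertical force through $I$ add up to
$$
\int_I\gf'^2\,dx+\bigl[\gf'w\bigr]_{\pp I}=\int_I\gf f(\gf)\,dx=2F_*-\frac{f(0)}2\sum_{\pp I}w^2+O(\|w\|_\infty^3).
$$
The vertical force equals $2F_*$. Adding the terms of order two, dividing by $\eps_i^2$ and passing to the limit, we find
$$
0=\int_I\bigl(z_x^2-f'(\gf)z^2-z_t^2\bigr)\,dx-f(0)\sum_{\pp I}z^2=-k^2(b_1^2+b_2^2)\int_I\psi^2\,dx .
$$
So $z=0$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:decay}, $d(t)\le Ce^{-\alpha t}$ for some $\alpha>0$. By \eqref{e:phase}, $s(t)$ converges at the same rate to some $s_\infty$. Hence $|u-U_{s_\infty}|\le Ce^{-\alpha t}$. The bounds on the derivatives follow from \eqref{e:w}. The bounds on $h_\pm-h$ follow because $U_x\neq0$ on the boundary. The last assertion is contained in Lemma~\ref{l:band} and Proposition~\ref{p:class}.
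\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
The curvature bound is Proposition~\ref{p:curv}. Cutting off the ends along slices and integrating $\Div S=0$ gives $\sum_i2F_ie_i=0$.

If there are two ends, then by \cite[(T3), (T8)]{RS} we have $\Omega=\{|x|<h(t)\}$ with $h$ bounded, after a rigid motion. The function $u$ is even in $x$, by uniqueness for the Cauchy problem. A component of $\{u_x>0\}\cap H$ would meet neither the axis nor the boundary. By \eqref{e:pic}, $u_x$ would then be a positive multiple of $u$, which fails on the axis. So $u$ is a band, and Proposition~\ref{p:class} applies.
\end{proof}

\section{A formula for the direction of the bifurcation}\label{s:bend}

We now turn to the domains \eqref{e:SS} in $\RR^{n+1}$. Put $m=n-1$ and $r=\|x\|$. Let $j_1<j_2<\dots$ be the positive zeros of the Bessel function $J_{(n-2)/2}$, and let $\gl=j_1^2$. From now on $\gf(r)$ is the first eigenfunction of the unit ball of $\RR^n$, with $\gf'(1)=-1$. For $k>0$ let $\psi_k$ be the regular solution of
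$$
\psi''+\frac mr\,\psi'+(\gl-k^2)\,\psi=0,\qquad\psi'(0)=0,\quad\psi(1)=1,
$$
and let $\Lambda(k)=\psi_k'(1)$. The product formula for Bessel functions \cite[\S15$\cdot$41]{Wa} gives
\begin{equation}\label{e:ML}
\Lambda(k)=-2\sum_{i\ge1}\frac{\gl-k^2}{j_i^2-\gl+k^2}.
\end{equation}
In particular $\Lambda'>0$. By \cite{SS}, the number $k_0=2\pi/T_0$ is determined by $\Lambda(k_0)=-m$. We set
$$
\psi=\psi_{k_0},\qquad \rho^2=\gl-k_0^2,\qquad g=2k_0^2-\rho^2-m,\qquad\sigma=m+\Lambda(2k_0)>0 .
$$

The branch $\Omega_s$ is constructed in \cite{SS} by the Crandall--Rabinowitz theorem, and is therefore locally unique. A translation by half a period reverses the sign of the first Fourier coefficient of the profile. So it maps $\Omega_s$ to $\Omega_{-s}$, and $T_{-s}=T_s$.

Dilate $\Omega_s$ so that its eigenvalue is $\gl$, and let $U$ be the solution with $|\nabla U|=1$ on the boundary. Let $2\pi/k$ be the new period, so that $\gl_1(\widetilde\Omega_s)T_s^2=4\pi^2\gl/k^2$. The first Fourier mode of $U$ is $\eps\,\psi_k(r)\cos kt$, where $\eps=s+O(s^2)$. We use $\eps$ as parameter. By the symmetry above, $k=k_0+k_2\eps^2+O(\eps^4)$.

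\begin{proposition}\label{p:k2}
$\displaystyle 4\Lambda'(k_0)\,k_2=\frac{g^2}{2\sigma}+m\,(k_0^2-\rho^2-m-1)$.
\end{proposition}

\begin{proof}
Write $\theta=kt$, $C=\cos\theta$ and $S=\sin\theta$. The branch is smooth, and
$$
U=(1+b\eps^2)\,\gf+\eps\,\psi_kC+\eps^2d\,\psi_{2k}\cos2\theta+O(\eps^3).
$$
No higher mode occurs at order $\eps^2$, because $m+\Lambda(lk_0)\neq0$ for $l\ge2$. The term of order $\eps^3$ has no $\cos\theta$-component. At that order we only need the $\cos\theta$-component of the equations, so we omit this term below. At $r=1$ the differential equations give
\begin{gather*}
\gf''=m,\qquad\gf'''=\gl-m^2-m,\qquad\gf''''=m^3+3m^2+2m-2m\gl,\\
\psi''=m^2-\rho^2,\qquad\psi'''=2m\rho^2-m^3-m^2,\qquad\psi_{2k_0}''=4k_0^2-\gl-m\Lambda(2k_0).
\end{gather*}
Solving $U=0$, we find that the boundary is $r=1+\eps C+\eps^2\eta_2+\eps^3\eta_3+\dots$, where
$$
\eta_2=-\tfrac m2C^2+d\cos2\theta,\qquad
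\eta_3=\bigl(\tfrac16\gf'''+\tfrac12\psi''\bigr)C^3-bC+d\,\Lambda(2k_0)\,C\cos2\theta .
$$
On the boundary, $U_r=-1+\eps^2X_2+\eps^3X_3+\dots$ with
\begin{align*}
X_2&=m\eta_2+\bigl(\tfrac12\gf'''+\psi''\bigr)C^2-b+d\,\Lambda(2k_0)\cos2\theta\\
&=\tfrac12(g-k_0^2)\,C^2-b+d\sigma\cos2\theta,\\
X_3&=m\eta_3+(\gf'''+\psi'')\,C\eta_2+\bigl(\tfrac16\gf''''+\tfrac12\psi'''\bigr)C^3\\
&\qquad+\bigl(\Lambda'(k_0)k_2+bm\bigr)C+d\,\psi_{2k_0}''\,C\cos2\theta\\
&=\Lambda'(k_0)k_2\,C+\tfrac m3(1-g)\,C^3+d\,(g+2k_0^2)\,C\cos2\theta ,
\end{align*}
and
$$
U_t^2=\eps^2k_0^2S^2+\eps^3k_0^2(8d-2m)\,S^2C+\dots
$$
We insert this into $U_r^2+U_t^2=1$. The $\cos2\theta$-component at order $\eps^2$ gives $d=-g/(4\sigma)$. The $\cos\theta$-component at order $\eps^3$ gives
$$
\Lambda'(k_0)k_2+\tfrac m4(1-g)+\tfrac d2(g+2k_0^2)=k_0^2\bigl(d-\tfrac m4\bigr).
$$
Substituting the value of $d$, we obtain the formula.
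\end{proof}

\begin{proposition}\label{p:sign}
We have $k_2>0$ for $n\le3$, and $k_2<0$ for $n\ge4$.
\end{proposition}

\begin{proof}
Let $B$ be the right side in Proposition~\ref{p:k2}. For $n=1$ we have $m=\rho=0$, so $B>0$.

Let $n\ge2$. Then $\rho^2>0$; put $y=\rho^2/k_0^2$. Expanding \eqref{e:ML} at its pole $k=0$ and using Bessel's equation gives $\sum_{i\ge2}(j_i^2-\gl)^{-1}=n/(4\gl)$. Since $m=2\sum_i\rho^2/(j_i^2-\rho^2)$, it follows that
\begin{equation}\label{e:y}
2y<m<2y+\frac n2\,\frac y{1+y}.
\end{equation}

{\it The case $n=2$.} Here $5.7<\gl<5.8$, and $\rho^2<\gl/3$ by \eqref{e:y}. So $k_0^2-\rho^2>1.9$ and $g>4.7$. With $\zeta^2=4k_0^2-\gl<3\gl$ we have $\sigma=1+\zeta I_1(\zeta)/I_0(\zeta)<5.2$. Hence $B>2-0.1>0$.

{\it The case $n=3$.} Here $\gl=\pi^2$ and $\tan\rho=-\rho$, so $2.02<\rho<2.03$. Then $g=2\pi^2-3\rho^2-2>5.37$. With $\zeta^2=3\pi^2-4\rho^2<13.3$ we have $\sigma=1+\zeta\coth\zeta<4.66$. Also $m(k_0^2-\rho^2-m-1)=2(\pi^2-2\rho^2-3)>-2.75$. Hence $B>3.09-2.75>0$.

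{\it The case $n\ge4$.} By \eqref{e:y}, $y>1$ and $y>(n-2)/4$. The test function $1-r^2$ gives $\gl\le n(n+4)/2$. Therefore
$$
k_0^2=\frac\gl{1+y}<\min\Bigl(\frac{n(n+4)}4,\ \frac{2n(n+4)}{n+2}\Bigr)\le3m,
$$
where the first entry serves for $n=4,5$ and the second for $n\ge6$. Moreover $k_0^2>m$, since $T_0<2\pi/\sqrt{n-1}$ by \cite{Si}. Thus $g=A_1-A_2$ with
$$
A_1=k_0^2-m\in(0,2m),\qquad A_2=\rho^2-k_0^2\in(0,\gl).
$$
Keeping only the first term of the series for $\sigma=\Lambda(2k_0)-\Lambda(k_0)$, we get $\sigma\ge3\gl/(2k_0^2)$. Since $k_0^2<\gl/2$ and $k_0^2<3m$,
$$
\frac{g^2}{2\sigma}\le\frac{k_0^2}{3\gl}\,(A_1^2+A_2^2)\le\frac23m^2+mA_2<m\,(A_2+m+1).
$$
This says that $B<0$.
\end{proof}

\section{Stability in $\RR^n\times S^1$}\label{s:stab}

Proposition~\ref{p:sign} proves the statements on $\gl_1T_s^2$ in Theorem~\ref{t:stab}. It remains to relate the sign of $k_2$ to minimality. Let $\widetilde\Omega$ be the quotient of the dilated domain, let $\mathcal H$ be the sum of the principal curvatures of its boundary, and put
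$$
Q(z)=\int_{\widetilde\Omega}\bigl(|\nabla z|^2-\gl z^2\bigr)+\int_{\pp\widetilde\Omega}\mathcal H z^2,\qquad z\in H^1(\widetilde\Omega).
$$
Since $U_{\nu\nu}=\mathcal H$ on the boundary, this is the quadratic form of \eqref{e:jac}.

We recall the second variation formula; see \cite{HP,CN}. With $c=1/\int U^2$, the domain $\widetilde\Omega$ is a critical point of $\gl_1+c\Vol$. If a normal velocity $a$ has mean zero, it is the trace of a solution $z$ of $\Delta z+\gl z=0$, and the second derivative of $\gl_1+c\Vol$ in the direction $a$ is $2c\,Q(z)$. Since $Q\ge0$ on $H^1_0$, this $z$ minimizes $Q$ among all extensions of $a$.

\begin{lemma}\label{l:index}
For small $\eps\ne0$, the kernel of $Q$ is spanned by the $n+1$ partial derivatives of $U$. The index of $Q$ is $2$ if $k_2>0$, and $1$ if $k_2<0$.
\end{lemma}

\begin{proof}
At $\eps=0$ we separate variables. On the unit ball with the boundary condition $\pp_rz+mz=0$, the Laplacian has the simple first eigenvalue $\rho^2$, with eigenfunction $\psi$. The functions $\pp_{x_i}\gf$ have eigenvalue $\gl$, and they are the ground states of angular degree one. All other eigenvalues exceed $\gl$; for radial eigenfunctions this holds because they vanish on a smaller sphere. So $Q$ has index $1$, and its kernel is spanned by the $\pp_{x_i}\gf$, $\psi\sin k_0t$ and $\psi\cos k_0t$.

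For small $\eps\neq0$ the partial derivatives of $U$ account for $n+1$ of the $n+2$ eigenvalues near zero. The remaining eigenvalue $\omega$ has an eigenfunction $z$ that is radial in $x$, even in $t$, and converges to $\psi\cos k_0t$.

The Jacobi field $v=\pp_\eps U$ is even in $t$ and has the same limit. Let $L=\pi/k$. Differentiating $U_t(x,L)=0$ in $\eps$ gives $v_t=-L'(\eps)\,U_{tt}$ on $t=L$. Green's formula on $\{0<t<L\}$ now yields
$$
\omega\int_{\{0<t<L\}}vz=-L'(\eps)\int_{\{t=L\}}z\,U_{tt}=\eps L'(\eps)\Bigl(k_0^2\int_{B^n}\psi^2+o(1)\Bigr).
$$
Hence $\omega$ has the sign of $-k_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stab}]
Let $n\le3$. Then $Q$ is negative definite on a plane, and this plane contains a non-zero function whose trace has mean zero. The corresponding volume-preserving deformation decreases $\gl_1$ to second order.

Let $n\ge4$. For the bilinear form of $Q$ we have $Q(U,z)=-\int_{\pp\widetilde\Omega}z$. So $U$ is a null vector that is not in the kernel, and its $Q$-orthogonal complement consists of the functions whose trace has mean zero. Since $Q$ has index $1$, it is non-negative on this complement, and vanishes there only on $\RR U\oplus\ker Q$. By the usual compactness argument,
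\begin{equation}\label{e:coer}
Q(z)\ge c'\,\|z\|^2_{H^{1/2}(\pp\widetilde\Omega)}
\end{equation}
with $c'>0$, whenever the trace of $z$ is orthogonal to the constants and to the components of $\nu$.

We pass from \eqref{e:coer} to minimality in the manner of \cite{DL}. After a small translation, a $C^2$-close domain $\Omega'$ is the normal graph of a function $a$ orthogonal to the components of $\nu$. If $\Omega'$ has the same volume as $\widetilde\Omega$, then $\int a=O(\|a\|_{L^2}^2)$. The harmonic extension $X$ of $a\nu$ satisfies
$$
\|X\|_{H^1}\le C\|a\|_{H^{1/2}},\qquad\|X\|_{C^1}\le C\|a\|_{C^2}.
$$
Pull back the Rayleigh quotient of $\Omega'$ by $\Id+X$. Its coefficients are analytic functions of $DX$. Since $U$ and $\nabla U$ are bounded, $U$ solves the new eigenvalue equation up to an error whose $H^{-1}$-norm is $O(\|X\|_{H^1})$. The second order expansion of the simple eigenvalue $\gl_1$ therefore has remainder $O(\|X\|_{C^1}\|X\|_{H^1}^2)$, and the same is true for the volume. By \eqref{e:coer},
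$$
\gl_1(\Omega')-\gl_1(\widetilde\Omega)\ge\bigl(cc'-C\|a\|_{C^2}\bigr)\,\|a\|_{H^{1/2}}^2 .
$$
This is positive for small $a\ne0$.
\end{proof}

\end{document}
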